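\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{thmint}{Theorem}
\renewcommand{\thethmint}{\Alph{thmint}}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{A Banach space with no reflexive subquotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46B03, 46B10, 46B20, 46B22}
\keywords{Quotients of subspaces, Hereditarily indecomposable spaces, Asplund spaces, Radon--Nikod\'ym property, Krein--Milman property}

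\begin{abstract}
A separable Banach space is constructed in which every infinite dimensional quotient of a closed subspace has non-separable dual, fails the Krein--Milman property and is hereditarily indecomposable. In particular, no such subquotient is reflexive, is isomorphic to $c_0$ or to a dual space, or has a shrinking or a boundedly complete basis. A variant of the construction gives a space which, together with its separable dual, has no subquotient that is reflexive or isomorphic to $c_0$. This cannot happen for a bidual.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of R. C. James \cite{J1}, a Banach space with a basis can fail to be reflexive for two reasons: the basis may fail to be shrinking, or it may fail to be boundedly complete. To construct a space with no reflexive subspace, one has to reproduce one of these failures in every block subspace. If $c_0$ and $\ell_1$ are to be avoided as well, this must be done by conditional means.

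The examples in the literature follow two patterns. In the first one, due to W. T. Gowers \cite{G} and developed in \cite{AAT}, infinite sums of special functionals are bounded. Every subspace then has non-separable dual, but the basis is boundedly complete and the space has the Radon--Nikod\'ym property (RNP). In the second pattern, sums of special vectors are bounded. This occurs in a predual from \cite{AAT}, in the space that S. A. Argyros and P. Motakis obtained by their dual method \cite{AM1}, and in their $\mathcal{L}_\infty$-space \cite{AM2}. These spaces contain no boundedly complete basic sequence, but their duals are separable. In both patterns one half of reflexivity survives. Moreover, classical structure that is absent from the subspaces may return in a quotient: the space from \cite{AM2} maps onto $c_0$.

It is therefore natural to allow both operations. By a \emph{subquotient} of $X$ we mean an \emph{infinite dimensional} space $Y/Z$, where $Z\subset Y$ are closed subspaces of $X$. A subquotient of a subquotient is again a subquotient. In finite dimensions, V. D. Milman's theorem \cite{Mi} shows how much regularity is gained by using the two operations together. Since $\ell_1$ maps onto $\ell_2$, the problem solved by Gowers takes the following form for subquotients. Does every infinite dimensional Banach space have a subquotient which is reflexive or isomorphic to $c_0$? One may ask for much less, namely for a subquotient which either has separable dual or has the RNP. V. Ferenczi \cite{F1,F2} showed that unconditional bases cannot always be recovered in subquotients, but his example is reflexive. Duals and certain quotients of spaces without reflexive subspaces are studied in \cite{AAT}. We know of no earlier answer to either question, and we answer both in the negative.

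The norming set of our space $\X$ is built on two forests. The odd forest carries functionals, and the sums along its branches are placed in the dual ball. The even forest carries exact vectors, and a functional is admitted only if it is bounded on the sums along its branches. The latter is the principle of the dual method of \cite{AM1}.

Subquotients bring two difficulties. A functional that vanishes on $Z$ need not be close to a finitely supported one, since it may have infinite tails along odd branches. Also, the constraint coming from the even forest has to be met by functionals that are given to us, rather than by ones we are free to choose. Both are resolved by one device. We allow several branches to be added with arbitrary signs, but only on the coordinates beyond the place where they have separated. We call such sums \emph{tests}. They force the tails to behave as in $c_0$, while they have little effect on sparse block sequences. A single combinatorial lemma then serves for both forests.

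The main properties of the space are collected below. All spaces are real, and HI stands for hereditarily indecomposable.

\begin{thmint}\label{A}
There is a Banach space $\X$ with a bimonotone basis such that every subquotient $V$ of $\X$ has the following properties.
\begin{itemize}
\item[(i)] The dual of $V$ is non-separable.
\item[(ii)] The space $V$ contains a non-empty closed bounded convex set without extreme points. It also fails the RNP and the point of continuity property.
\item[(iii)] The space $V$ is HI.
\item[(iv)] Every bounded linear operator on $V$ is a strictly singular perturbation of a multiple of the identity.
\end{itemize}
Moreover, $\X^*$ contains no shrinking and no boundedly complete basic sequence.
\end{thmint}

Thus no subquotient of $\X$ is reflexive, is isomorphic to $c_0$ or to a dual space, or has a shrinking, a boundedly complete or an unconditional basis. In \cite{AM1} the analogue of (iv) is proved for block subspaces. It is also shown there that the product of two strictly singular operators is compact, a property which we do not claim for $\X$.

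Deleting the constraint gives a dual pair, and this is as far as one can go.

\begin{thmint}\label{B}
The following hold.
\begin{itemize}
\item[(i)] There is a Banach space $\X_0$ with a shrinking basis such that no subquotient of $\X_0$ or of $\X_0^*$ is reflexive or isomorphic to $c_0$.
\item[(ii)] The bidual of every infinite dimensional Banach space has a subquotient which is reflexive or isomorphic to $c_0$.
\end{itemize}
\end{thmint}

Part (ii) is a short consequence of known results, chiefly of \cite{ADK}.

Several ingredients are borrowed. The weighted operations, $\ell_1$-averages and rapidly increasing sequences come from \cite{S,GM,AD}, and the coding from \cite{MR}. Infinite special functionals come from \cite{G}. Duals which are $c_0(\Gamma)$ modulo the span of the biorthogonal functionals appear in \cite{AT,AAT}. Lemma \ref{forest} descends from the analysis of segments in the James tree space \cite{J2}. Choosing vectors in $Y$ together with functionals in $Z^\perp$ is the approach of \cite{F1}. Convex sets parametrized by atomless measures are a familiar source of sets without extreme points, see \cite{BR,Sc}.

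\section{The norming set of the space $\X$}

In this section we define the tests and then the norming set. The exact vectors are defined in terms of the norm, and the norm in terms of the exact vectors. The two are therefore constructed together, one coordinate at a time.

For $x\in c_{00}$ and an interval $E$ of $\N$, $Ex$ is the restriction of $x$ to $E$, and $\ran x$ is the smallest interval containing $\supp x$. Relations such as $x<y$, $N<x$ and $x<N$ refer to supports. We write $\langle u,z\rangle=u(z)=\sum_iu_iz_i$. A vector is \emph{rational} if its coordinates are rational. A sequence $(z_l)_l$ in $c_{00}$ is \emph{escaping} if for every $N$ we have $N<z_l$ for all large $l$. We identify $\R^N$ with the vectors supported in $[1,N]$.

\subsection{The parameters}
Put $n_0=4$ and $m_1=128$. Given $n_{j-1}$ and $m_j$, let $\delta_j=2^{-j-2}/n_{j-1}$ and define $\beta_j\in(0,1)$ by $n_{j-1}^{\beta_j}=2$. Choose an integer $n_j>\max\{n_{j-1},m_j^j\}$ so large that
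$$\kappa_j:=m_jn_j^{-\beta_j}\leqslant \frac{\delta_j}{2n_{j-1}},$$
and then an integer $m_{j+1}\geqslant\max\{8n_j,4m_j/\delta_j\}$. We obtain
\begin{equation}\label{par1}
\sum_j\frac1{m_j}\leqslant\frac1{64},\qquad \sum_j\kappa_j\leqslant\sum_j\delta_j\leqslant\frac1{16},\qquad \kappa_j+\sum_{i>j}\frac{m_j}{m_i}\leqslant\delta_j,
\end{equation}
as well as
\begin{equation}\label{par2}
\sum_{i>j}\Big(\frac2{m_i}+\delta_i\Big)\leqslant\frac1{n_j}\qquad\text{for all }j\geqslant0.
\end{equation}

\subsection{Special sequences and tests}
Fix a one-to-one function $\sigma$ from the pairs $(w,u)$, with $w\in\N$ and $u\in c_{00}$ rational, into $\N$. We choose it so that $\sigma(w,u)$ has the parity of $w$, $w<\sigma(w,u)$ and $u<\sigma(w,u)$.

Let $L$ be the set of odd numbers or the set of even numbers. A \emph{system} is a family $\U=(U_w)_{w\in L}$ of symmetric subsets of $c_{00}$ containing $0$, such that $w<u$ for all $u\in U_w$.

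\begin{dfn}
A \emph{special sequence} of $\U$ is a finite or infinite sequence $s=(w_i,u_i)_i$, with $u_i\in U_{w_i}$, such that $u_i$ is rational and $w_{i+1}=\sigma(w_i,u_i)$ whenever $i$ is not the last index. The $w_i$ are its \emph{weights} and the $u_i$ are its \emph{terms}. Finite special sequences are called \emph{segments} and infinite ones \emph{branches}.
\end{dfn}

The terms of $s$ are successive. We also write $s$ for their formal sum, and $s^{>K}$ for the sum of the terms of weight greater than $K$.

Write $w\preceq w'$ if some segment has first weight $w$ and last weight $w'$. Since $\sigma$ is one-to-one, a weight has at most one immediate predecessor, and it determines the term attached to that predecessor. Hence $(L,\preceq)$ is a forest and a branch is determined by its weights. Two branches either coincide from some point on or have only finitely many weights in common.

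\begin{dfn}
An \emph{$N$-segment} is a segment whose first weight is at most $N$ and whose other weights exceed $N$. A \emph{test} of $\U$ with \emph{threshold} $N$ is a vector
$$g=E\Big(\sum_{w\in A}\e_ws_w\Big),$$
where $A\subset L\cap[1,N]$, $s_w$ is an $N$-segment with first weight $w$, $\e_w=\pm1$, and $E$ is an interval contained in $(N,\infty)$. We put $p_\U(z)=\sup|\langle g,z\rangle|$, where the supremum is over all tests.
\end{dfn}

A test always comes with its representation. The segments $s_w$ have no weight in common, so $g=\sum_jg_j$, where $g_j=\pm Eu$ if $u$ is the term of weight $j$, and $g_j=0$ if the weight $j$ does not occur. We set $g^{>K}=\sum_{j>K}g_j$.

\begin{rmk}\label{tests}
The following are immediate.
\begin{itemize}
\item[(i)] If $g$ is a test, then so are its restrictions to intervals and $g-g^{>K}$. Hence $|\langle g^{>K},z\rangle|\leqslant2p_\U(z)$.
\item[(ii)] Every segment is a test. If its first weight is at most $N$, then on $(N,\infty)$ it agrees with the $N$-segment that starts at its last weight not exceeding $N$.
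\item[(iii)] If the signs $\e_w$ are replaced by numbers in $[-1,1]$, one obtains a convex combination of tests.
\end{itemize}
\end{rmk}

\subsection{The norming set}
We define subsets $W^N$, $\F_j^N$ and $\E_j^N$ of $\R^N$, for $j\in\N$, starting with $\{0\}$ when $N=0$.

\begin{dfn}\label{norming}
Assume that the sets of stage $N-1$ are defined.
\begin{itemize}
\item[(a)] A sum $\psi=\phi_1+\dots+\phi_n$ is \emph{$(j,N)$-admissible} if $n\leqslant n_j$, $j<\phi_1<\dots<\phi_n$ and
\begin{equation}\label{constraint}
|\psi(v^{>j})|\leqslant1\quad\text{for every test $v$ of }(\E_w^{N-1})_{w\text{ even}}.
\end{equation}
\item[(b)] $W^N$ and $\F_j^N$ are the smallest closed, convex, symmetric subsets of $\R^N$, with $\F_j^N$ supported in $(j,N]$, such that:
\begin{itemize}
\item[--] $W^{N-1}\cup\{e_N^*\}\subset W^N$ and $\F_j^{N-1}\subset\F_j^N\subset W^N$,
\item[--] $\psi/m_j\in\F_j^N$ for every $(j,N)$-admissible sum $\psi$ of elements of $W^N$,
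\item[--] every test of $(\F_w^N)_{w\text{ odd}}$ belongs to $W^N$.
\end{itemize}
\item[(c)] For $x\in\R^N$ put $\|x\|=\sup\{\phi(x):\phi\in W^N\}$ and
$$|x|_n=\sup\Big\{\sum_{p=1}^n\|E_px\|:\ E_1<\dots<E_n\text{ intervals}\Big\}.$$
A sequence $(y_i)_{i=1}^d$ in $\R^N$ is a \emph{$j$-RIS} if there are integers $j\leqslant K_1<\dots<K_d$ with $K_1<y_1<K_2<\dots<K_d<y_d$ such that
\begin{itemize}
\item[(R1)] $|y_i|_{n_{K_i}}\leqslant1$ for all $i$, and
\item[(R2)] $\sum_i|g^{>K_i}(y_i)|\leqslant1$ for every test $g$ of $(\F_w^N)_{w\text{ odd}}$.
\end{itemize}
The set $\E_j^N$ consists of all vectors $c(y_1+\dots+y_d)$, where $(y_i)_{i=1}^d$ is a $j$-RIS, $d\leqslant n_j$ and $|c|\leqslant\kappa_jd^{\beta_j-1}$.
\end{itemize}
\end{dfn}

The conditions in (b) are preserved by intersections. They hold for the cube $[-1,1]^N$ together with the cubes of radius $1/m_j$ on $(j,N]$, so the smallest sets exist. In (c) we have $|c|\leqslant\kappa_j$ and $|c|d\leqslant m_j$, and for $d=n_j$ the value $c=m_j/n_j$ is allowed.

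\begin{lem}\label{consistent}
The sets $W^N$ and $\F_j^N$ are closed under restrictions to intervals. Restrictions to intervals contained in $[1,N-1]$ belong to $W^{N-1}$ and $\F_j^{N-1}$ respectively. Consequently, the norms of different stages agree and $\E_j^{N-1}=\E_j^N\cap\R^{N-1}$.
\end{lem}

\begin{proof}
We use induction on $N$. Let $W'$ and $\F_j'$ consist of those elements of $W^N$ and $\F_j^N$ whose restrictions all behave as stated. By minimality it suffices to check that these sets satisfy (b). Only the last two conditions need an argument.

If $\psi$ is $(j,N)$-admissible, then so is $E\psi$, because $(E\psi)(v^{>j})=\psi((Ev)^{>j})$. It is also $(j,N-1)$-admissible, because $\E_w^{N-2}\subset\E_w^{N-1}$.

If $g$ is a test with terms in the sets $\F_w'$, then $Eg$ is a test. Suppose that $E\subset[1,N-1]$. In each segment, replace the first term which is not supported in $[1,N-1]$ by its restriction to this interval, and delete all later terms. This does not change the components of $Eg$, and it represents $Eg$ as a test of $(\F_w^{N-1})_{w\text{ odd}}$.

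The same truncation shows that, for vectors in $\R^{N-1}$, condition (R2) means the same at stages $N-1$ and $N$.
\end{proof}

Let $W$, $\F_j$ and $\E_j$ be the unions over $N$, and let $\X$ be the completion of $c_{00}$ under $\|\cdot\|$. The elements of $\E_j$ are the \emph{exact vectors} of weight $j$. Tests and branches of $(\F_w)_{w\text{ odd}}$ are called \emph{odd}, and those of $(\E_w)_{w\text{ even}}$ are called \emph{even}.

\begin{rmk}\label{basics}
The following facts come from Lemma \ref{consistent} and minimality.
\begin{itemize}
\item[(i)] The unit vectors form a normalized bimonotone basis of $\X$, and $W=B_{\X^*}\cap c_{00}$. Condition (R2) holds for all odd tests.
\item[(ii)] The set $G$ that consists of the $\pm e_i^*$, the elements of the $\F_j$ and the odd tests is 1-norming.
\item[(iii)] Every $f\in\F_j$ is a limit of convex combinations of functionals $\psi/m_j$, where $\psi$ is a $(j,N)$-admissible sum of elements of $W^N$ for some $N$. In particular, $|f(x)|\leqslant|x|_{n_j}/m_j$.
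\item[(iv)] Conversely, let $j<\phi_1<\dots<\phi_n$ be in $W$, with $n\leqslant n_j$. If their sum $\psi$ satisfies $|\psi(v^{>j})|\leqslant1$ for all even tests $v$, then $\psi/m_j\in\F_j$.
\item[(v)] Since $\|x\|_\infty\leqslant\kappa_w$ for $x\in\E_w$, (iv) gives $e_i^*/m_j\in\F_j$ for $i>j$. By convexity, every $f\in\F_j$ is a limit of rational elements of $\F_j$ supported in $\ran f$.
\end{itemize}
\end{rmk}

Each $|\cdot|_n$ extends to a norm on $\X$ with $\|x\|\leqslant|x|_n\leqslant n\|x\|$. Counting the pairs $(p,i)$ for which $E_p$ meets $\ran x_i$, we get
\begin{equation}\label{count}
|x_1+\dots+x_r|_n\leqslant(r+n)\max_i\|x_i\|\qquad\text{for }x_1<\dots<x_r.
\end{equation}

\section{The action of tests on block sequences}

The lemma of this section is purely combinatorial. It will be applied to odd tests acting on vectors and to even tests acting on functionals.

\begin{lem}\label{forest}
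Let $\U$ be a system and let $(z_l)_l$ be an escaping sequence with $p_\U(z_l)\leqslant1$ for all $l$.
\begin{itemize}
\item[(a)] There is a subsequence along which $\langle b,z_l\rangle$ converges for every branch $b$.
\item[(b)] Assume that $\lim_l\langle b,z_l\rangle=0$ for every branch $b$, and let $\nu:\N\to\N$. Then there are a subsequence $y_k=z_{l_k}$, strictly increasing integers $K_k$ with $K_k<y_k<K_{k+1}$ and $l_k\geqslant\nu(K_k)$, and numbers $\lambda_w\geqslant0$ with $\sum_w\lambda_w\leqslant2$, such that
\begin{gather}
\sum_k|\langle g^{>K_k},y_k\rangle|\leqslant11\quad\text{for every test }g,\label{high}\\
|\langle u,y_k\rangle|\leqslant\lambda_w\quad\text{whenever }w\leqslant K_k\text{ and }u\in U_w.\label{low}
\end{gather}
\end{itemize}
\end{lem}

\begin{proof}
Pass to a subsequence so that, for all $w\in L$ and $N\geqslant w$, the limits
\begin{align*}
\mu_N(w)&=\lim_l\sup\{|\langle s,z_l\rangle|:s\text{ is an $N$-segment starting at }w\},\\
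\lambda_w'&=\lim_l\sup\{|\langle u,z_l\rangle|:u\in U_w\}
\end{align*}
exist. The definition of a test gives $\sum_{w\leqslant N}\mu_N(w)\leqslant1$. Since $\lambda'_w\leqslant\mu_N(w)$, we also have $\sum_w\lambda_w'\leqslant1$. Put $\lambda_w=\lambda'_w+2^{-w}$ and $\mu(w)=\mu_w(w)$. Note that $\mu(w)$ takes all segments starting at $w$ into account.

If $w\preceq w'$, then $\mu(w')\leqslant\mu(w)$. Indeed, a segment starting at $w'$ can be extended backwards to $w$ by terms supported before $w'$. By Remark \ref{tests}(ii), the sum of $\mu$ over any antichain is at most $1$. Hence $H(\e)=\{w:\mu(w)>\e\}$ is downwards closed and its antichains have bounded size. It follows that $H(\e)$ has only finitely many maximal chains.

If $b$ is a branch with weights $(w_i)_i$, then $\limsup_l|\langle b,z_l\rangle|\leqslant\inf_i\mu(w_i)$. This is non-zero for only countably many $b$, so a diagonal argument proves (a).

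We turn to (b). We choose $K_k$, $y_k$ and $M_k$ inductively, starting with $M_0=1$. Given $M_{k-1}$, put $\e_k=2^{-k}/(7M_{k-1})$ and $H_k=H(\e_k)$. Choose $K_k>M_{k-1}$ larger than all elements of the finite maximal chains of $H_k$. Then choose $l_k\geqslant\nu(K_k)$, larger than the earlier indices, so large that $K_k<y_k$, that \eqref{low} holds, and that
\begin{itemize}
\item[(1)] $|\langle s,y_k\rangle|\leqslant\mu_N(w)+\e_k$ for all $w\leqslant N\leqslant K_k$ and all $N$-segments $s$ starting at $w$,
\item[(2)] $|\langle b^{>K_k},y_k\rangle|\leqslant\e_k$ for the finitely many branches $b$ given by the infinite maximal chains of $H_k$.
\end{itemize}
Finally, choose $M_k>K_k$ with $\supp y_k\subset(K_k,M_k]$.

Let $s$ be an $N$-segment starting at $w_1$. For the indices $k$ with $M_{k-1}\geqslant N$ we estimate $a_k=|\langle s^{>K_k},y_k\rangle|$. If $s$ has no weight in $(K_k,M_k]$, then $a_k=0$. If $s$ has a weight in $H_k$ that exceeds $M_k$, then this weight lies on one of the branches $b$ in (2). In that case $s$ and $b$ have the same terms with weights in $(K_k,M_k]$, so $a_k\leqslant\e_k$.

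Let $k_1<k_2<\cdots$ be the remaining indices. Since $s^{>K_k}$ is a difference of two $N$-segments starting at $w_1$, we have
$$a_{k_i}\leqslant2(\mu_N(w_1)+\e_{k_i})\qquad\text{for }i=1,2.$$
For $i\geqslant3$, let $w$ be the last weight of $s$ not exceeding $K_{k_i}$. As $s$ has a weight in $(K_{k_{i-1}},M_{k_{i-1}}]$, we get $w>M_{k_{i-2}}$. Therefore $w\notin H_{k_{i-2}}$. Now $s^{>K_{k_i}}$ is a difference of two segments starting at $w$, and so
$$a_{k_i}\leqslant2(\mu(w)+\e_{k_i})\leqslant4\e_{k_{i-2}}.$$
Altogether,
\begin{equation}\label{onesegment}
\sum_{k:\,M_{k-1}\geqslant N}a_k\leqslant4\mu_N(w_1)+7\sum_{k:\,M_{k-1}\geqslant N}\e_k.
\end{equation}

Let now $g$ be a test with threshold $N$ and interval $E$. It has at most $N$ segments. By \eqref{onesegment}, the indices with $M_{k-1}\geqslant N$ and $(K_k,M_k]\subset E$ contribute at most $4+\sum_k7M_{k-1}\e_k=5$ to \eqref{high}. At most three other indices contribute: two for which an end of $E$ cuts $(K_k,M_k]$, and one with $M_{k-1}<N<M_k$. By Remark \ref{tests}(i), each of them contributes at most $2$.
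\end{proof}

\section{Estimations on exact vectors}

In this section we show that exact vectors and even tests have norm at most $2$, and that vectors and functionals of different weights are almost orthogonal. For $\phi\in c_{00}$ we write $\|\phi\|_{(j)}=\sup\{|\phi(x)|:x\in\E_j\}$.

\begin{lem}\label{exact}
For every $j$ the following hold.
\begin{itemize}
\item[(i)] If $f\in\F_j$, then $\|f\|_{(j)}\leqslant1$.
\item[(ii)] If $f\in\F_i$ with $i>j$, then $\|f\|_{(j)}\leqslant\delta_j$. If $g$ is an odd test, then $\|g^{>j}\|_{(j)}\leqslant\delta_j$.
\item[(iii)] If $\phi_1<\dots<\phi_n$ are in $W$ and $n\leqslant n_{j-1}$, then
$$\Big\|\sum_p\phi_p\Big\|_{(j)}\leqslant2\max_p\|\phi_p\|_{(j)}+\delta_j.$$
\item[(iv)] Every $x\in\E_j$ has $\|x\|\leqslant2$. If $f\in\F_i$ with $i<j$, then $\|f\|_{(j)}\leqslant5/m_i$.
\end{itemize}
\end{lem}

\begin{proof}
Let $x=c(y_1+\dots+y_d)\in\E_j$, with integers $K_k$ as in Definition \ref{norming}. By (R1), $|f(y_k)|\leqslant1/m_i$ whenever $f\in\F_i$ and $i\leqslant K_k$. As $|c|d\leqslant m_j$, this gives (i).

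If $f\in\F_i$, then $f$ vanishes on $y_k$ when $K_{k+1}\leqslant i$. So at most one index $k$ with $K_k<i$ contributes, and $|f(x)|\leqslant\kappa_j+m_j/m_i$. For an odd test we write $g^{>j}=g^{>K_k}+\sum_{j<i\leqslant K_k}g_i$, where $g_i\in\F_i$. By (R2),
$$|g^{>j}(x)|\leqslant\kappa_j+\sum_{i>j}m_j/m_i.$$
Now (ii) follows from \eqref{par1}.

For (iii), let $I_p=\{k:\ran y_k\subset\ran\phi_p\}$. The sequence $(y_k)_{k\in I_p}$ is a $j$-RIS, so
$$\Big|\phi_p\Big(c\sum_{k\in I_p}y_k\Big)\Big|\leqslant\Big(\frac{\#I_p}{d}\Big)^{1-\beta_j}\|\phi_p\|_{(j)}.$$
By H\"older's inequality, the sum of these coefficients is at most $n^{\beta_j}\leqslant2$. If any other $y_k$ meets some $\phi_p$, then its range contains an endpoint of $\ran\phi_p$. There are at most $2n$ such indices. By (R1), each of them contributes at most $|c|\,|y_k|_n\leqslant\kappa_j$, and $2n\kappa_j\leqslant\delta_j$.

For (iv), put $A=\sup\{\|x\|:x\in\E_j\}$, which is at most $m_j$. By (iii) and Remark \ref{basics}(iii), $\|f\|_{(j)}\leqslant(2A+1)/m_i$ for $f\in\F_i$ with $i<j$. Together with (i) and (ii), this shows that every $\phi\in G$ satisfies
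$$\|\phi\|_{(j)}\leqslant\sum_{i<j}\frac{2A+1}{m_i}+1+\delta_j\leqslant\frac{2A+1}{64}+\frac{17}{16}.$$
Since $G$ is norming, $A$ obeys the same bound. Hence $A\leqslant2$, and both assertions follow.
\end{proof}

\begin{lem}\label{even}
Let $v$ be an even test.
\begin{itemize}
\item[(i)] If $f\in\F_j$, then $|f(v^{>j})|\leqslant2/m_j$.
\item[(ii)] If $g$ is an odd test and $j\geqslant0$, then $|g^{>j}(v^{>j})|\leqslant1/n_j$.
\item[(iii)] We have $\|v\|\leqslant2$.
\end{itemize}
\end{lem}

\begin{proof}
For (i) it suffices to show that $|\psi(v^{>j})|\leqslant2$ for every $(j,N)$-admissible sum $\psi$ of elements of $W^N$. In each segment of $v$, consider the first term $c(y_1+\dots+y_d)$ which is not supported in $[1,N-1]$. Keep only those $y_k$ which are supported in $[1,N-1]$, and delete all later terms of the segment. We obtain a test $\tilde v$ of $(\E_w^{N-1})_{w\text{ even}}$, so $|\psi(\tilde v^{>j})|\leqslant1$.

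In each segment, at most one of the discarded vectors $y_k$ meets $[1,N]$. If it belongs to a term of weight $w>j$, then it contributes at most $\kappa_w|y_k|_{n_j}\leqslant\kappa_w$. Thus $|\psi(v^{>j})|\leqslant1+\sum_w\kappa_w\leqslant2$.

For (ii), an odd and an even weight are never equal, so
$$g^{>j}(v^{>j})=\sum_{i>j}g_i(v^{>i})+\sum_{w>j}g^{>w}(v_w).$$
Here $v_w=\pm Ex$ with $x\in\E_w$, and the restriction to $E$ may be moved onto $g$. By (i) and Lemma \ref{exact}(ii), the sum is at most $\sum_{i>j}(2/m_i+\delta_i)$ in modulus. Now apply \eqref{par2}.

For (iii) we evaluate the elements of $G$ on $v$. We have $|e_i^*(v)|\leqslant\sum_w\kappa_w$. Odd tests are covered by (ii) with $j=0$. For $f\in\F_j$, (i) and Lemma \ref{exact} give $|f(v)|\leqslant2/m_j+1+\sum_{w<j}\delta_w\leqslant2$.
\end{proof}

\section{The dual of the space $\X$}

The aim of this section is Proposition \ref{dual}. It says that every $w^*$-null sequence of functionals can be used to build elements of $\F_j$, up to a small error, even when its members are far from being finitely supported.

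Let $\X_*$ be the closed span of $(e_i^*)_i$ in $\X^*$. Let $\Gamma$ be the set of odd branches which cannot be extended backwards. The terms of $\gamma\in\Gamma$ sum in the $w^*$-topology to a functional $b_\gamma\in B_{\X^*}$. For a finitely supported $c:\Gamma\to\R$ we put $b(c)=\sum_\gamma c(\gamma)b_\gamma$.

\begin{lem}\label{closure}
Every $\phi$ in the $w^*$-closure $\overline G$ of $G$ can be written as $\phi=b(c)+\rho$, with $\|c\|_\infty\leqslant1$ and $\dist(\rho,\X_*)\leqslant1/64$.
\end{lem}

\begin{proof}
First let $f$ be in the $w^*$-closure of $\F_j$, and suppose that $\dist(f,\X_*)>t$. There is a normalized block sequence $(x_i)_i$ with $f(x_i)>t$ for all $i$. By Remark \ref{basics}(iii) and \eqref{count}, $tr\leqslant(r+n_j)/m_j$ for all $r$. Hence $\dist(f,\X_*)\leqslant1/m_j$.

Let $\phi$ be the $w^*$-limit of a sequence in $G$. Limits of coordinate functionals lie in $\X_*$, and a sequence whose weights or thresholds tend to infinity has limit zero. So it remains to consider tests with the same threshold, the same set $A$ of first weights and the same signs. We may assume that their intervals converge pointwise to a tail of $\N$, since otherwise we get $\phi\in\X_*$.

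After passing to a subsequence, one of two things happens for each $w\in A$. The first possibility is that, for every $i$, the $i$-th weight of the segment starting at $w$ is eventually constant. Then the segments converge to a branch. The second possibility is that there is a last position at which the weight is eventually constant, with value $j$, while the next weight is absent or tends to infinity. Then we may assume that the segments converge to a finitely supported functional plus an element of the $w^*$-closure of $\F_j$.

Different elements of $A$ give disjoint branches and different weights $j$. The result follows from $\sum_j1/m_j\leqslant1/64$.
\end{proof}

\begin{prp}\label{nol1}
The following hold.
\begin{itemize}
\item[(i)] A bounded escaping sequence $(z_k)_k$ in $\X$ is weakly null if $b_\gamma(z_k)\to0$ for every $\gamma\in\Gamma$.
\item[(ii)] The space $\X$ does not contain $\ell_1$.
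\item[(iii)] For every $\phi\in B_{\X^*}$ and $\e>0$ there is a finitely supported $c$ with $\|c\|_\infty\leqslant2$ and $\dist(\phi-b(c),\X_*)<\e$.
\end{itemize}
\end{prp}

\begin{proof}
(i) Let $a$ be the supremum of $\limsup_k|\phi(z_k)|$ over $\phi\in B_{\X^*}$. By Lemma \ref{closure}, $\limsup_k|\phi(z_k)|\leqslant a/64$ for $\phi\in\overline G$. Every element of $B_{\X^*}$ is the barycenter of a probability measure on $\overline G$. Fatou's lemma gives $a\leqslant a/64$, so $a=0$.

(ii) By (i) and Lemma \ref{forest}(a), every normalized block sequence has a subsequence whose consecutive differences are weakly null. Hence no block sequence is equivalent to the unit vector basis of $\ell_1$.

(iii) By Haydon's theorem \cite{H}, if a space does not contain $\ell_1$, then every $w^*$-compact convex subset of its dual is the norm closed convex hull of its extreme points. The extreme points of $B_{\X^*}$ lie in $\overline G$. Let $B$ and $R$ be the images in $\X^*/\X_*$ of $B_{\X^*}$ and of $\{b(c):\|c\|_\infty\leqslant1\}$. Lemma \ref{closure} gives $B\subset R+\frac12B$. Iterating, $B\subset2R+2^{-n}B$ for all $n$.
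\end{proof}

\begin{prp}\label{dual}
Every $w^*$-null sequence in $B_{\X^*}$ has a subsequence $(\phi_k)_k$ such that the differences $\psi_k=\phi_{2k-1}-\phi_{2k}$ have the following property. For all $j$ and $M$ there is $k_0$ such that, for every $A\subset[k_0,\infty)$ with $\#A\leqslant n_j$, there is $f\in\F_j$ with $M<f$ and
$$\Big\|\frac1{m_j}\sum_{k\in A}\psi_k-100f\Big\|\leqslant\frac6{m_j}.$$
In particular, $\|\sum_{k\in A}\psi_k\|\leqslant101m_j$.
\end{prp}

\begin{proof}
We may assume that the restriction of $\phi_k$ to $[1,k]$ has norm at most $2^{-k}$. By Proposition \ref{nol1}(iii), there are finitely supported $c_k:\Gamma\to[-2,2]$ and strictly increasing $N_k>k$ such that the functionals
$$h_k=(k,N_k]\,\phi_k\qquad\text{and}\qquad t_k=(N_k,\infty)\,b(c_k)$$
satisfy $\|\phi_k-h_k-t_k\|\leqslant2^{1-k}$. Taking $N_k$ large enough, we also have:
\begin{itemize}
\item[($*$)] for the branches in $\bigcup_{l\leqslant k}\supp c_l$, the last weights not exceeding $N_k$ exist, are pairwise distinct and are greater than $k$.
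\end{itemize}
These properties pass to subsequences, and we still have $k<h_k$ after reindexing.

By Lemma \ref{even}(iii), $|h_k(v)|\leqslant2$ for all even tests $v$. By Lemma \ref{forest}(a) we may assume that $(h_k)_k$ converges on every even branch. We may also assume that $(c_k)_k$ converges pointwise, and then that $d_k=c_{2k-1}-c_{2k}$ has modulus at most $2^{-k}$ on $\bigcup_{l\leqslant2k-2}\supp c_l$. It follows that
\begin{equation}\label{five}
\sum_k|d_k(\gamma)|\leqslant5\qquad\text{for all }\gamma\in\Gamma.
\end{equation}

Put $z_k=(h_{2k-1}-h_{2k})/4\in W$. Lemma \ref{forest}(b) applies to $(z_k)_k$ and the even system. Passing to a subsequence of the pairs, we may assume that $(z_k)_k$ satisfies \eqref{high} and \eqref{low}, with integers $K_k$ and numbers $\lambda_w$. Let $A$ be as in the statement, with $\min A>j+M$ and $K_{\min A}\geqslant j$. We treat heads and tails separately.

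\emph{The heads.} Let $v$ be an even test with interval $E$. At most two of the $z_k$ are cut by $E$, and each of these has $|z_k(v^{>j})|\leqslant2$. Let $A'$ be the set of $k\in A$ with $\ran z_k\subset E$. Then
$$\sum_{k\in A'}z_k(v^{>j})=\sum_{k\in A'}z_k(v^{>K_k})+\sum_{w>j}\ \sum_{k\in A',\,K_k\geqslant w}z_k(v_w).$$
The first sum is at most $11$ in modulus. For $w>j$ we have $\#A'\leqslant n_{w-1}$. So \eqref{low} and Lemma \ref{exact}(iii) bound the inner sum by $2\lambda_w+\delta_w$, and the double sum is at most $5$ in modulus. Hence $|\sum_{k\in A}z_k(v^{>j})|\leqslant20$. By Remark \ref{basics}(iv),
$$\frac1{m_j}\sum_{k\in A}(h_{2k-1}-h_{2k})\in80\F_j.$$

\emph{The tails.} Cut $t=\sum_{k\in A}(t_{2k-1}-t_{2k})$ at the points $N_{2k-1}$ and $N_{2k}$, $k\in A$. We obtain fewer than $2n_j$ finitely supported pieces and one last infinite piece. On the interval which follows the cut $N_l$, the functional $t$ agrees with $b(c)$ for some $c$ supported in $\bigcup_{i\leqslant l}\supp c_i$. By \eqref{five}, $\|c\|_\infty\leqslant7$, and $\|c\|_\infty\leqslant5$ for the last piece.

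By ($*$) and Remark \ref{tests}, each finite piece is $7$ times a convex combination of odd tests all of whose weights exceed $j$. For the same reason, the last piece has norm at most $5$. Divide the finite pieces into two families of at most $n_j$ members. By Lemma \ref{even}(ii) and Remark \ref{basics}(iv), the sum of each family lies in $7m_j\F_j$. Thus $t/m_j$ is within $5/m_j$ of $14\F_j$.

The remaining errors add up to at most $1/m_j$. All heads and pieces are supported after $M$, and $80\F_j+14\F_j\subset100\F_j$. This completes the proof.
\end{proof}

\section{Exact sequences in subquotients}

We now show that exact vectors of every weight can be found close to $Y$, and that they are seen by functionals from $Z^\perp$ which are close to $\F_j$. Throughout the section, $Y/Z$ is a subquotient of $\X$ and $Q:\X\to\X/Z$ is the quotient map. We identify $(\X/Z)^*$ with $Z^\perp$. By Proposition \ref{nol1}(ii) and Rosenthal's theorem \cite{R}, every bounded sequence in $\X$ has a weakly Cauchy subsequence.

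\begin{rmk}\label{standard}
Let $(v_k)_k$ be weakly null in $\X/Z$ and let $(\phi_k)_k$ lie in the unit ball of $Z^\perp$. Passing to a subsequence, $(\phi_k)_k$ has a $w^*$-limit $\phi$. The sequence $((\phi_k-\phi)/2)_k$ is then $w^*$-null, and its value on $v_k$ is $\phi_k(v_k)/2+o(1)$. If $(\phi_k)_k$ is itself $w^*$-null, then along a subsequence $\sum_{k\ne l}|\phi_k(v_l)|<\infty$.
\end{rmk}

\begin{dfn}
A sequence $(y_k)_k$ in $\X$ is \emph{flat} if it is weakly null and $\limsup_k|y_k|_n\leqslant14$ for every $n$.
\end{dfn}

\begin{lem}\label{flat}
There is a flat sequence $(y_k)_k$ in $Y$ with $\|Qy_k\|\geqslant1/4$ for all $k$.
\end{lem}

\begin{proof}
Take a bounded sequence in $Y$ whose image is separated, and consider differences of a weakly Cauchy subsequence. This gives a normalized weakly null sequence $(v_k)_k$ in $Y/Z$. By Ramsey's theorem we may assume that, for every $n$, the norms $\|v_{k_1}+\dots+v_{k_n}\|$ with $k_1<\dots<k_n$ converge to a number $a(n)$ as $k_1\to\infty$. The function $a$ is subadditive.

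By Remark \ref{standard}, along a subsequence there is a $w^*$-null sequence $(\phi_k)_k$ in the unit ball of $Z^\perp$ with $\phi_k(v_k)\to1/2$ and $\sum_{k\ne l}|\phi_k(v_l)|<\infty$. Evaluate the functional $\sum_{k\in A}\psi_k$ of Proposition \ref{dual} on $\sum_{k\in A}v_{2k-1}$. We get
\begin{equation}\label{growth}
a(n_j)\geqslant\frac{n_j}{202m_j}\geqslant\frac{n_j^{1-1/j}}{202}\qquad\text{for all }j.
\end{equation}
In particular $a$ is unbounded and, being subadditive, it never vanishes.

Fix $N\geqslant4$. There is $n$ with $a(Nn)\geqslant Na(n)/2$. Otherwise $a(N^r)\leqslant(N/2)^r$ for all $r$. Expanding $n$ in base $N$ would then give $a(n)=O(n^{1-1/\log_2N})$, contrary to \eqref{growth}. Put
$$u_l=(v_{ln+1}+\dots+v_{ln+n})/a(n).$$
Then $(u_l)_l$ is weakly null and $\|u_l\|\to1$. The average of any $N$ distinct terms with large indices has norm at least $1/3$.

A subsequence of $(u_l)_l$ has weakly null liftings of norm at most $3$. To see this, take liftings $\tilde u_l\in Y$ of norm at most $5/4$ and assume that they are weakly Cauchy. By Mazur's theorem there are convex combinations $\hat u_l$ of $(\tilde u_k)_{k\geqslant l}$ with $\|Q\hat u_l\|\to0$. Choose $z_l\in Z$ with $\|\hat u_l-z_l\|\to0$. For large $l$, the vectors $\tilde u_l-z_l$ are the required liftings.

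Passing to a subsequence, these liftings are within $1/N$ of successive blocks of norm at most $3$. Take averages of consecutive groups of $N$ of them. By \eqref{count}, we obtain a weakly null sequence in $Y$ whose terms $y$ satisfy $|y|_N\leqslant7$ and $\|Qy\|\geqslant1/3$.

For each $N\geqslant4$, choose a term $y^N$ of this sequence so far out that $\|Qy^N-Qy^{N'}\|\geqslant1/4$ for $N'<N$. This is possible by the weak lower semicontinuity of the norm. The consecutive differences of a weakly Cauchy subsequence of $(y^N)_N$ have the desired properties.
\end{proof}

\begin{dfn}
A \emph{$j$-exact sequence} for $Y/Z$ is a sequence of quadruples $(x_r,f_r,x_r',f_r')_r$ such that:
\begin{itemize}
\item[(i)] $(x_r)_r$ is weakly null in $Y$ and $(f_r)_r$ is $w^*$-null in $Z^\perp$,
\item[(ii)] $(x_r')_r$ and $(f_r')_r$ are escaping sequences of rational elements of $\E_j$ and $\F_j$ respectively,
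\item[(iii)] $\|x_r-x_r'\|\to0$, and $\|f_r-f_r'\|\leqslant1/m_j$ for all $r$.
\end{itemize}
\end{dfn}

\begin{prp}\label{pairs}
Let $(y_k)_k$ be a flat sequence in $Y$ and let $(\phi_k)_k$ be $w^*$-null in the unit ball of $Z^\perp$. Let $\mathcal S$ be a finite set of bounded operators $S:Y\to\X/Z$ for which $a(S)=\lim_k\phi_k(Sy_k)$ exists. Then for every $j$ there is a $j$-exact sequence, with $f_r\in\operatorname{span}\{\phi_k:k\geqslant r\}$, such that
$$\lim_rf_r(Sx_r)=a(S)/20000\qquad\text{for all }S\in\mathcal S.$$
\end{prp}

\begin{proof}
Pass to a subsequence so that $\sum_{k\neq l}|\phi_k(Sy_l)|<\infty$ for $S\in\mathcal S$, and so that the conclusion of Proposition \ref{dual} holds. Choose an escaping sequence of rational vectors $u_k$ with $\|u_k-y_{2k-1}/200\|\to0$. It is weakly null, and $\limsup_k|u_k|_n<1/11$ for all $n$.

Discard finitely many terms and apply Lemma \ref{forest}(b) to $(11u_k)_k$ and the odd system. Choose $\nu$ so that $|u_l|_{n_K}\leqslant1$ for $l\geqslant\nu(K)$. We obtain an infinite set $P$ such that $(u_k)_{k\in A}$ is a $j$-RIS for every finite $A\subset P$ with $\min A$ large.

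Take sets $A_r\subset P$ of cardinality $n_j$, with $\min A_r$ increasing fast enough, and put
$$x_r=\frac{m_j}{200n_j}\sum_{k\in A_r}y_{2k-1},\qquad x_r'=\frac{m_j}{n_j}\sum_{k\in A_r}u_k,\qquad f_r=\frac1{100m_j}\sum_{k\in A_r}\psi_k.$$
Proposition \ref{dual} and Remark \ref{basics}(v) provide $f_r'$. Finally, $20000f_r(Sx_r)$ is the average of $\phi_{2k-1}(Sy_{2k-1})$ over $A_r$, plus cross terms which tend to zero.
\end{proof}

\begin{cor}\label{theta}
Let $\theta=1/160000$. For every subquotient and every $j$ there is a $j$-exact sequence with $f_r(x_r)\to\theta$.
\end{cor}

\begin{proof}
Take $(y_k)_k$ from Lemma \ref{flat}, and $\phi_k$ in the unit ball of $Z^\perp$ with $\phi_k(y_k)=1/4$. By Remark \ref{standard}, Proposition \ref{pairs} applies with $a(Q)=1/8$.
\end{proof}

\section{Dependent sequences and the structure of the subquotients}

In this section we prove parts (i), (ii) and (iii) of Theorem \ref{A}. Each proof chooses quadruples $(x_i,f_i,x_i',f_i')$ one after another. The $i$-th one is taken from a $w_i$-exact sequence, where $w_i$ may depend on the earlier choices.

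Let $0<\e\leqslant1$ and a finite set of operators $\mathcal S$ containing $Q$ be given. By going far enough in each exact sequence, we shall always arrange the following for all $S\in\mathcal S$.
\begin{itemize}
\item[(D1)] The vectors $x_i'$ and $f_i'$ are supported after all earlier $x_l'$ and $f_l'$, after $i$, and after any other integer prescribed at this step.
\item[(D2)] We have $\|x_i-x_i'\|\leqslant\e2^{-i}$, and $f_i(Sx_i)$ is within $\e2^{-i}$ of the corresponding limit along the exact sequence.
\item[(D3)] We have $\sum_{l<i}(|f_i(Sx_l)|+|f_l(Sx_i)|)\leqslant\e2^{-i}$.
\end{itemize}
Then $\|x_i\|\leqslant3$ and $\|f_i\|\leqslant2$. Unless stated otherwise, we use the exact sequences of Corollary \ref{theta}, with $\mathcal S=\{Q\}$ and $\e=\theta/8$. In that case
\begin{equation}\label{biorth}
f_i(x_i)\geqslant7\theta/8\qquad\text{and}\qquad\sum_{i\ne l}|f_i(x_l)|\leqslant\theta/8,
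\end{equation}
where the last sum is over all pairs.

Such a choice is an \emph{odd dependent sequence} if $w_1$ is odd and $w_{i+1}=\sigma(w_i,f_i')$. It is an \emph{even dependent sequence} if $w_1$ is even and $w_{i+1}=\sigma(w_i,x_i')$. In the odd case the $f'_i$ form an odd branch and $\sum_i\|f_i-f'_i\|\leqslant1$. So the partial sums of $\sum_if_i$ have norm at most $2$, and they converge in the $w^*$-topology to some $\Phi\in Z^\perp$. In the even case, Lemma \ref{even}(iii) shows that the partial sums of $\sum_ix_i$ have norm at most $3$.

We shall also index the choices by the dyadic tree $D=\bigcup_{n\geqslant0}\{-1,1\}^n$, enumerated level by level. We write $\Delta=\{-1,1\}^\N$, and $[t]$ for the set of $\xi\in\Delta$ which extend $t$.

\begin{thm}\label{nonAsplund}
Every subquotient $Y/Z$ of $\X$ has non-separable dual.
\end{thm}

\begin{proof}
Choose quadruples indexed by $D$, with $w_\varnothing$ odd and $w_{t^\frown e}=\sigma(w_t,ef_t')$ for $e=\pm1$. For $\xi\in\Delta$, the functionals $\xi_{n+1}f'_{\xi|n}$, $n\geqslant0$, form an odd branch. Hence
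$$\Phi_\xi=w^*\text{-}\sum_{n\geqslant0}\xi_{n+1}f_{\xi|n}$$
is an element of $Z^\perp$. If $\xi$ and $\zeta$ split at the node $t$, then \eqref{biorth} gives $|(\Phi_\xi-\Phi_\zeta)(x_t)|\geqslant\theta$. Since $x_t\in Y$ and $\|x_t\|\leqslant3$, the $\Phi_\xi$ define an uncountable separated family in $(Y/Z)^*$.
\end{proof}

\begin{thm}\label{KMP}
Every subquotient $Y/Z$ of $\X$ contains a non-empty closed bounded convex set without extreme points. It fails the RNP and the point of continuity property.
\end{thm}

\begin{proof}
Choose quadruples indexed by $D$, with $w_\varnothing$ even and $w_{t^\frown e}=\sigma(w_t,ex_t')$. Using (D1), we take the vectors $x'_t$ of level $n$ to be supported after $N_n=\max_{|t|=n}w_t$. By (D2) and \eqref{biorth} we have $x'_t\neq0$. So the weights of each level are distinct, and those of level $n+1$ exceed $N_n$. Note also that $(f_t)_{t\in D}$ is $w^*$-null, since $(f_t')_t$ is bounded and escaping and $w_t\to\infty$.

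For a probability measure $\nu$ on $\Delta$ put
$$a_t(\nu)=\nu([t^\frown1])-\nu([t^\frown(-1)]),\qquad R_n(\nu)=\sum_{|t|<n}a_t(\nu)Qx_t.$$
For $n<n'$ we have
$$\sum_{n\leqslant|t|<n'}a_t(\nu)x_t'=\sum_{|s|=n}\int_{[s]}\sum_{n\leqslant i<n'}\xi_{i+1}x'_{\xi|i}\,d\nu(\xi).$$
On $[s]$ the integrand is an $N_n$-segment which starts at $w_s$ and is supported after $N_n$. By Remark \ref{tests}(iii), the right hand side is $\max_{|s|=n}\nu([s])$ times a convex combination of even tests. Lemma \ref{even}(iii) yields
\begin{equation}\label{tail}
\|R_{n'}(\nu)-R_n(\nu)\|\leqslant2\max_{|s|=n}\nu([s])+\sum_{|t|\geqslant n}\|x_t-x_t'\|.
\end{equation}
If $\nu$ is atomless, then $R(\nu)=\lim_nR_n(\nu)$ therefore exists and has norm at most $3$. The map $R$ is affine, so $C=\{R(\nu):\nu\text{ atomless}\}$ is a bounded convex subset of $Y/Z$.

We show that $C$ is closed. Let $R(\nu_i)\to v$, and assume that $\nu_i\to\nu$ in the $w^*$-topology. Put $\eta_t=\sum_{s\ne t}|f_t(x_s)|$. Then $|f_t(R(\nu_i))-a_t(\nu_i)f_t(x_t)|\leqslant\eta_t$ for all $i$, and hence
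$$|f_t(v)-a_t(\nu)f_t(x_t)|\leqslant\eta_t.$$
Both $f_t(v)$ and $\eta_t$ tend to zero along $D$, so $a_t(\nu)\to0$. For every $\xi\in\Delta$ we have $|a_{\xi|n}(\nu)|\to\nu(\{\xi\})$. Thus $\nu$ is atomless. Since $R_n(\nu_i)\to R_n(\nu)$ for each $n$, \eqref{tail} gives $v=R(\nu)\in C$.

The map $R$ is one-to-one. Indeed, if $\nu\neq\nu'$, then the numbers $\alpha_t=a_t(\nu)-a_t(\nu')$ are not all zero. For a node $t$ with $|\alpha_t|\geqslant\frac12\sup_s|\alpha_s|$, \eqref{biorth} gives $f_t(R(\nu)-R(\nu'))\ne0$. Every atomless probability measure is the midpoint of two distinct ones, so $C$ has no extreme point.

In a space with the RNP, in particular in a space with a boundedly complete basis, every non-empty closed bounded convex set has an extreme point \cite{DU}. An infinite dimensional space with the point of continuity property contains a boundedly complete basic sequence \cite{GhM}. Since the span of such a sequence would be a subquotient of $\X$, the last assertion follows.
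\end{proof}

The next lemma is used both for the HI property and for the operators.

\begin{lem}\label{weak}
Consider an odd dependent sequence, and let $\Phi=w^*$-$\sum_if_i$.
\begin{itemize}
\item[(i)] We have $\Phi(Sx_i)-f_i(Sx_i)\to0$ for every $S\in\mathcal S$.
\item[(ii)] If $f_i(x_i)\to0$, then $(x_i)_i$ is weakly null.
\item[(iii)] If $(f_i(x_i))_i$ converges, then $(x_{2i-1}-x_{2i})_i$ is weakly null.
\end{itemize}
\end{lem}

\begin{proof}
Assertion (i) follows from (D3). Let $\gamma_0\in\Gamma$ be the branch which contains the $f_i'$. By (D1), $b_{\gamma_0}(x_i')=f_i'(x_i')$ for large $i$, and $f_i'(x_i')-f_i(x_i)\to0$.

Let $\gamma\neq\gamma_0$. For large $i$, $w_i$ is not a weight of $\gamma$. By Lemma \ref{exact}, the terms of $\gamma$ with weight greater than $w_i$ contribute at most $\delta_{w_i}$ to $b_\gamma(x_i')$, and a term of weight $j<w_i$ contributes at most $5/m_j$. Each fixed term vanishes on $x_i'$ for large $i$. Hence $b_\gamma(x_i')\to0$. Now (ii) and (iii) follow from Proposition \ref{nol1}(i) and (D2).
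\end{proof}

\begin{thm}\label{HI}
Every subquotient of $\X$ is HI.
\end{thm}

\begin{proof}
Let $Y_1/Z$ and $Y_2/Z$ be infinite dimensional closed subspaces of $\X/Z$. Choose an odd dependent sequence with $x_{2i-1}\in Y_1$ and $x_{2i}\in Y_2$. By Lemma \ref{weak}, $\Phi(x_i)\to\theta$ and $(x_{2i-1}-x_{2i})_i$ is weakly null. By Mazur's theorem there are convex combinations $y_1=\sum_ia_ix_{2i-1}\in Y_1$ and $y_2=\sum_ia_ix_{2i}\in Y_2$ for which $\Phi(y_1)\geqslant\theta/2$ and $\|y_1-y_2\|$ is as small as we please. As $\Phi\in Z^\perp$ and $\|\Phi\|\leqslant2$, we have $\|Qy_1\|\geqslant\theta/4$. So the unit spheres of $Y_1/Z$ and $Y_2/Z$ are at distance zero.
\end{proof}

\section{Operators and dual spaces}

In this last section we complete the proof of Theorem \ref{A} and we prove Theorem \ref{B}.

\begin{thm}
Let $V=Y/Z$ be a subquotient of $\X$ and let $T:V\to V$ be a bounded linear operator. Then $T-\lambda I$ is strictly singular for some $\lambda\in\R$.
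\end{thm}

\begin{proof}
Take $(y_k)_k$ from Lemma \ref{flat} and put $v_k=Qy_k$. We claim that $\dist(Tv_k,\R v_k)\to0$. Otherwise, along a subsequence, there are $\phi_k$ in the unit ball of $Z^\perp$ with $\phi_k(v_k)=0$ and $\inf_k\phi_k(Tv_k)>0$. By Remark \ref{standard}, Proposition \ref{pairs} applies with $\mathcal S=\{Q,TQ\}$, $a(Q)=0$ and $a(TQ)>0$. Choose an odd dependent sequence from the resulting exact sequences. By Lemma \ref{weak}, $(x_i)_i$ is weakly null, whereas $\Phi(TQx_i)\to a(TQ)/20000>0$. This is impossible, and the claim is proved.

It follows that $\|(T-\lambda I)v_k\|\to0$ along a subsequence, for some $\lambda$. As $(v_k)_k$ is seminormalized and weakly null, $T-\lambda I$ has arbitrarily small norm on the spans of suitable basic subsequences. By Theorem \ref{HI}, the unit sphere of each such span is at distance zero from that of any infinite dimensional subspace of $V$. So $T-\lambda I$ is not bounded below on any such subspace.
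\end{proof}

\begin{thm}
No basic sequence in $\X^*$ is shrinking or boundedly complete.
\end{thm}

\begin{proof}
Both properties pass to block bases. So we may consider a seminormalized $w^*$-null basic sequence $(\eta_k)_k$. By \cite{JR}, after passing to a subsequence, the $\eta_k$ are the biorthogonal functionals of a basis of $\X/Z$, where $Z=\bigcap_k\ker\eta_k$.

Apply Lemma \ref{flat} with $Y=\X$. A subsequence of $(Qy_k)_k$ is a small perturbation of a block basis in $\X/Z$. So, along a subsequence, there is a block basis $(\phi_k)_k$ of $(\eta_k)_k$ in the unit ball with $\lim_k\phi_k(y_k)=a>0$. It is $w^*$-null. We use the exact sequences which Proposition \ref{pairs} gives for these data, with $\theta'=a/20000$ in place of $\theta$. In a dependent sequence we may then take $(f_i)_i$ to be a block basis of $(\eta_k)_k$. It is seminormalized by \eqref{biorth}.

For an odd dependent sequence, the partial sums of $\sum_if_i$ are bounded. So $(\eta_k)_k$ is not boundedly complete. For an even one, let $x^{**}$ be a $w^*$-cluster point of the partial sums of $\sum_ix_i$. Then $x^{**}(f_i)\geqslant3\theta'/4$ for all $i$. So $(f_i)_i$ is not weakly null, and $(\eta_k)_k$ is not shrinking.
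\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
(i) Let $\X_1$ be the space obtained by deleting condition \eqref{constraint} from Definition \ref{norming}. Lemma \ref{even} is lost. Apart from its role in even dependent sequences and in Theorem \ref{KMP}, it was used only to verify \eqref{constraint} in Proposition \ref{dual}. That verification is now unnecessary, as it is enough to make the heads successive. Hence Theorem \ref{nonAsplund} holds for $\X_1$, and no subquotient of $\X_1$ is reflexive or isomorphic to $c_0$.

In $\X_1$, any successive vectors $x_1<\dots<x_{n_j}$ supported after $j$ satisfy $\|\sum_kx_k\|\geqslant m_j^{-1}\sum_k\|x_k\|$. Since $n_j/m_j\to\infty$, the basis is boundedly complete. Thus $\X_1=\X_0^*$, where $\X_0$ is the closed span of $(e_i^*)_i$, and this basis of $\X_0$ is shrinking.

The dual of a subquotient $V$ of $\X_0$ is a subquotient of $\X_1$. So $V$ is not reflexive. Nor is it isomorphic to $c_0$, since then $\ell_1$, and hence $\ell_2$, would be a subquotient of $\X_1$.

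(ii) We may assume that the given space $X$ is separable. Suppose that $X^{**}$ has no subquotient which is reflexive or isomorphic to $c_0$. By \cite{J1}, a space with an unconditional basis is reflexive or contains $c_0$ or $\ell_1$. So no subquotient of $X^{**}$ has an unconditional basis. In particular, $X$ does not contain $\ell_1$. Neither does $X^*$, for otherwise $X^{**}$ would map onto $\ell_\infty$.

By \cite{ADK}, if a separable space does not contain $\ell_1$ and has non-separable dual, then its bidual contains an unconditional basic sequence. Hence $X^*$ is separable. If $X^{**}$ were non-separable, the same theorem would give an unconditional basic sequence in $X^{***}$. A space whose dual contains such a sequence has a quotient with an unconditional basis (\cite{HJ}, see also \cite{ADK}), and this is excluded for $X^{**}$. So $X^{**}$ is separable. But then $X$ contains an infinite dimensional reflexive subspace \cite{JR}, a contradiction.
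\end{proof}

\end{document}
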